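\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amssymb,mathtools,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The fundamental gap in locally symmetric spaces]{Integrated concavity and the sharp fundamental gap for small convex domains in locally symmetric spaces}
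\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the sharp fundamental gap estimate $\lambda_2-\lambda_1\geq 3\pi^2/D^2$ for all convex potentials on all convex domains of sufficiently small diameter $D$ in a symmetric space of compact type, of any rank. On every locally symmetric space with sectional curvatures in $[0,A]$ we obtain $\lambda_2-\lambda_1\geq 3\pi^2/D^2-C_nA$. Ground states on these spaces need not be log-concave, or even quasiconcave. The proofs rest instead on two concavity principles which hold after integration.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
One of the main uses of concavity principles is to bound the gap between the first two Dirichlet eigenvalues $\lambda_1<\lambda_2$ of $-\Delta+V$. On a convex domain of diameter $D$ in $\R^n$ with $V$ convex, a sharp form of log-concavity of the ground state gives $\lambda_2-\lambda_1\geq 3\pi^2/D^2$ \cite{AC}. Aryan and Law \cite{AL} proved a concavity principle on locally symmetric spaces with nonnegative curvature, but it does not apply to ground states. It is now known that no pointwise principle of this kind can apply: unless the curvature is constant, there are arbitrarily small convex domains whose ground states have non-convex superlevel sets \cite{Hsu,Xia}.

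In this paper we show that the sharp gap estimate survives this failure. Throughout, $\M$ is a complete Riemannian manifold of dimension $n\geq2$ with $\nabla R=0$. A \emph{convex domain} is a bounded open set $\Omega\subset\M$ in which any two points are joined by a unique minimizing geodesic of $\M$, and which contains this geodesic. A \emph{convex potential} is a bounded function $V$ on $\Omega$ which is convex along geodesics. Our main result is the following.

\begin{theorem}[Sharp gap estimate]\label{thm:sharp}
Let $\M$ be a locally symmetric space with nonnegative sectional curvature and positive Ricci curvature. For every $K\geq0$ there is $D_0=D_0(\M,K)>0$ such that
\[
\lambda_2-\lambda_1\geq\frac{3\pi^2}{D^2}+K
\]
for every convex domain $\Omega\subset\M$ of diameter $D\leq D_0$ and every convex potential $V$.
\end{theorem}

If Euclidean factors are allowed, we obtain an estimate whose error depends only on the dimension and the curvature bound.

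\begin{theorem}[Uniform gap estimate]\label{thm:uniform}
Let $\M$ be a locally symmetric space with sectional curvatures in $[0,A]$. For every convex domain $\Omega\subset\M$ of diameter $D$ and every convex potential $V$,
\[
\lambda_2-\lambda_1\geq\frac{3\pi^2}{D^2}-C_nA.
\]
\end{theorem}

The first step towards both theorems is a substitute for log-concavity. It says that the ground state measure gives exponentially small mass to the set where log-concavity fails by a large multiple of $A$.

\begin{theorem}[Integrated concavity principle]\label{thm:concavity}
There are constants $c_n,C_n>0$ with the following property. In the setting of Theorem \ref{thm:uniform}, suppose that $0<AD^2\leq c_n$, and let $u>0$ be the ground state with $\int_\Omega u^2=1$. Then
\[
\int_\Omega\tr\exp\Big(\frac{\nabla^2\log u}{C_nA}\Big)\,u^2\leq1.
\]
\end{theorem}

Proposition \ref{prop:two-point} below is a two-point counterpart, with the sharp Euclidean modulus of concavity.

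\begin{remark}[Scope]
No constant above depends on $V$, on the inradius of $\Omega$, or on the curvature of $\partial\Omega$. For this reason the results do not follow by perturbing the Euclidean theorem. In normal coordinates the metric differs from the flat one by $O(AD^2)$, and this only controls the eigenvalues up to $O(AD^2\lambda_1)$ when $V=0$. On thin domains that error is arbitrarily large compared with $D^{-2}$.
\end{remark}

\begin{remark}[Limitations]
We do not prove the bound $3\pi^2/D^2$ for convex domains of large diameter, nor on curved spaces with a Euclidean factor. The constant $D_0$ comes from a compactness argument and is not explicit.
\end{remark}

\subsection{Background}
Brascamp and Lieb \cite{BL} proved that ground states of convex potentials on convex domains in $\R^n$ are log-concave. Singer, Wong, Yau and Yau \cite{SWYY} reproved this by a continuity method and deduced a gap estimate. The sharp constant is due to Andrews and Clutterbuck \cite{AC}. Gong, Li and Luo \cite{GLL} recast their proof in terms of mirror coupling, and Amato, Bucur and Fragal\`a \cite{ABF} showed that domains which are close to equality are thin.

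On $\Sph^n$ the sharp estimate holds for $V=0$ \cite{SWW,HWZ,DSW}. Cho, Wei and Yang \cite{CWY} gave a coupling proof which allows potentials under an additional spectral condition. Gap estimates on positively curved surfaces were obtained in \cite{KNTW} under assumptions on derivatives of the curvature. In negative curvature there is no bound of the form $c/D^2$ \cite{BCNSWW,KN}.

For the other symmetric spaces, the results known to us concern $\CP^m$. Xia \cite{XiaCP} for $m=2$ and Cho \cite{Cho} for all $m$ proved log-concavity and gap bounds when the principal curvatures of $\partial\Omega$ exceed a positive threshold. Hsu \cite{Hsu} then showed that quasiconcavity fails on small convex domains in every locally symmetric space of nonnegative, non-constant curvature, and also on $\Sph^n$ with a convex potential. Xia \cite{Xia} extended the first of these statements to all manifolds of non-constant curvature with $n\geq3$. We know of no earlier sharp gap estimate for general convex domains in a compact symmetric space of higher rank.

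\subsection{Proof sketch}
In both the one-point and the two-point computations, curvature contributes a term $\inner{N}{-\nabla^2u/u}$, where $N\geq0$ is built from Jacobi operators. This term has no sign, and its size is that of the kinetic energy. After integration against $u^2$, however, it is bounded below by a multiple of $-\int(|\nabla\sqrt N|^2+\tr N)u^2$, with no reference to $\lambda_1$ (Lemma \ref{lem:parts}). It is essential that $N$ may be degenerate here, since in higher rank every direction lies in a flat.

For Theorem \ref{thm:concavity} we test the equation for $\nabla^2\log u$ against its own exponential. For the gap we run the mirror coupling of \cite{GLL,CWY} with a suitable weight. Then $N$ is a marginal of an occupation measure, and we bound $\nabla\sqrt N$ by the dissipation of the matrix entropy $\tr N\log N$. This proves Theorem \ref{thm:uniform} with a nonnegative term to spare. If Theorem \ref{thm:sharp} failed, that term would be small, and the coupled pair would be confined to a single diameter of $\Omega$. We rule this out by following the angular momentum of the geodesic which joins the pair.

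\subsection{Organization}
In \S\ref{sec:prelim} we fix notation and derive the differential identities. The concavity principles are proved in \S\ref{sec:concavity}, and the gap estimates in \S\ref{sec:gap}. In \S\ref{sec:examples} we discuss sharpness and examples.

\section{Ground states on locally symmetric spaces}\label{sec:prelim}

\subsection{Setup and normalization}\label{subsec:setup}
Rescale so that $D=\pi$. The sectional curvatures then lie in $[0,\delta]$, where $\delta=AD^2/\pi^2$. We always assume that $\delta>0$ is smaller than a dimensional constant. This is no restriction for Theorem \ref{thm:uniform}, which is trivial for larger $\delta$. The letters $c,C$ denote positive constants depending only on $n$, while $c_\Omega,C_\Omega$ may depend on all the data.

Since $\Omega$ is contractible, it lifts to the universal cover. This is a symmetric space with injectivity radius at least $\pi/\sqrt\delta$ \cite{Cr}, so the lift is convex and has the same diameter. We may thus assume that $\M$ is simply connected.

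The distance to $\partial\Omega$ is concave \cite{CG}. Adding a small multiple of a squared distance function to its negative, and to $V$, gives strictly convex functions. By \cite{GW} these are uniform limits of smooth functions with positive Hessian. In this way $\Omega$ is exhausted by smooth strictly convex domains carrying smooth convex potentials. The eigenvalues converge, and the ground states converge in $C^2_{\rm loc}$. It therefore suffices to treat the following situation (for Theorem \ref{thm:concavity}, by Fatou's lemma):
\begin{equation}\label{eq:standing}
\Omega=\{\chi<0\},\qquad \chi,V\in C^\infty(\bar\Omega),\qquad \nabla^2\chi>0,\qquad\nabla^2V\geq0,\qquad\operatorname{diam}\Omega<\pi.
\end{equation}
Writing $\Gamma=\lambda_2-\lambda_1$, we must prove $\Gamma\geq3-C\delta$ for Theorem \ref{thm:uniform}. For Theorem \ref{thm:sharp} we must prove $\Gamma\geq3+K\delta$ when $\delta$ is small in terms of $\M$ and $K$.

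Let $o$ be the minimum point of $\chi$. In normal coordinates on $B(o,10)$ the metric is within $O(\delta)$ of the Euclidean one in each $C^m$ norm. We fix a radially parallel orthonormal frame $E_1,\dots,E_n$, so that $|\nabla E_i|\leq C\delta$.

Let $R_X=R(\cdot,X)X\geq0$ be the Jacobi operator. The curvature operator $\mathcal R$ of a nonnegatively curved symmetric space is nonnegative. Hence
\begin{equation}\label{eq:root}
R_X=\mathsf r_X\mathsf r_X^*,\qquad\text{where}\quad\mathsf r_X^*Y=\mathcal R^{1/2}(X\wedge Y).
\end{equation}
The tensor $\mathsf r$ is parallel and $|\mathsf r|\leq C\sqrt\delta$.

For the normalized ground state $u$, put
\[
d\mu=u^2\,d\mathrm{vol},\qquad v=-\log u,\qquad p=\nabla v,\qquad H=\nabla^2v,\qquad W=H-p\otimes p=-\frac{\nabla^2u}{u}.
\]
The operator $L=\Delta-2\nabla_p$ is symmetric with respect to $\mu$. Norms $\|\cdot\|_q$, and integrals with no measure indicated, refer to $\mu$. Let $\cH=u^{-1}H^1_0(\Omega)$ be the completion of the smooth compactly supported functions or tensors in the norm $\|Y\|_\cH^2=\|Y\|_2^2+\|\nabla Y\|_2^2$.

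By the Hopf lemma, $u$ is comparable to the distance to $\partial\Omega$. Since $|p|+|W|\leq C_\Omega/u$, we have $p,W\in L^{5/2}(\mu)$. Hardy's inequality gives $\|Y/u\|_2\leq C_\Omega\|Y\|_\cH$. Strict convexity of $\partial\Omega$ gives, as in \cite{Kor,SWYY},
\begin{equation}\label{eq:boundary}
H\geq c_\Omega/u\quad\text{near }\partial\Omega.
\end{equation}

\subsection{One-point identities}
The eigenvalue equation reads $\Delta v=\lambda_1-V+|p|^2$. Differentiating, and commuting derivatives with $\nabla R=0$, we get
\begin{equation}\label{eq:LH}
Lp=\Ric p-\nabla V,\qquad LH=2H^2-\nabla^2V+\Ric H+H\Ric-2\mathring RW,
\end{equation}
where $(\mathring RW)(X,X)=\inner{R_X}{W}$.

\begin{lemma}\label{lem:parts}
Every vector field $Y\in\cH$ satisfies
\begin{gather}
\int W(Y,Y)\geq\frac12\int\inner pY^2-C\|Y\|_\cH^2,\label{eq:W}\\
\|Y\|_2^2\leq C\|\nabla Y\|_2^2+C\int H_+(Y,Y).\label{eq:Friedrichs}
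\end{gather}
\end{lemma}
\begin{proof}
By density we may take $Y$ smooth with compact support. Put $\dv_\mu Y=\dv Y-2\inner pY$. The integrated Bochner formula is
\begin{equation}\label{eq:Bochner}
\int(\dv_\mu Y)^2=\int\Big(\tr(\nabla Y\circ\nabla Y)+(\Ric+2H)(Y,Y)\Big).
\end{equation}
Thus $\int W(Y,Y)\geq\int\big(\frac12(\dv_\mu Y)^2-\inner pY^2\big)-C\|Y\|^2_\cH$. The last integrand is at least $\frac12\inner pY^2-\frac32(\dv Y)^2$, which proves \eqref{eq:W}.

The field $\Xi=\frac12\nabla d(o,\cdot)^2$ satisfies $|\Xi|\leq\pi$ and $\nabla\Xi\geq\frac12$. Integrating $\dv_\mu(\inner\Xi YY)$ gives $\|Y\|_2\leq2\pi(\|\nabla Y\|_2+\|\dv_\mu Y\|_2)$. Now \eqref{eq:Friedrichs} follows from \eqref{eq:Bochner}, since $\Ric\leq n\delta$ can be absorbed.
\end{proof}

\subsection{Two-point identities}
For distinct $x,y\in\Omega$, let $s=\frac12d(x,y)\in(0,\frac\pi2)$, and let $e$ be the unit tangent of the geodesic from $x$ to $y$. We identify $T_y\M$ with $T_x\M$ by parallel transport, and regard $e$ and the tensors built from it as based at $x$. Define $F$, $z$ and $Z$ by
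\[
p_y-p_x=Fe+z,\qquad z\perp e,\qquad Z=F-2\tan s.
\]
The concavity estimate of \cite{AC} states that $Z\geq0$ in $\R^n$.

Put $T=\sqrt{R_e}\tan(s\sqrt{R_e})$, and let $S=\sqrt{R_e}/\sin(2s\sqrt{R_e})$ on $e^\perp$, with $Se=0$. Then $sR_e\leq T\leq C\delta s$, and $\frac1{2s}\leq S\leq\frac1s$ on $e^\perp$. Since $R_e$ is parallel along the geodesic, the Jacobi fields are explicit, and they give
\begin{equation}\label{eq:Hessd}
\nabla d=(-e,e),\qquad\nabla^2d\,(a,a')=\big(-S(a'-a)-Ta,\ S(a'-a)-Ta'\big).
\end{equation}
The generator of the mirror coupling is
\[
\cL=\sum_i\nabla^2_{\xi_i,\xi_i}-2\nabla_{(p_x,p_y)},\qquad\xi_i=\big(E_i,\ E_i-2\inner{E_i}ee\big),\quad E_i=E_i(x).
\]
It does not depend on the frame, and it acts as $L$ on functions of $x$ alone or of $y$ alone. By \eqref{eq:Hessd},
\begin{equation}\label{eq:Ls}
\nabla_{\xi_i}s=-\inner{E_i}e,\qquad\nabla_{\xi_i}e=TE_i,\qquad\cL s=-(Z+2\tan s+\tr T).
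\end{equation}

\begin{lemma}\label{lem:LZ}
We have $\cL e=b-2Sz-2Tp_x$ with $|b|\leq C\delta$. With $k=2\sec^2s+\frac14Z$,
\begin{equation}\label{eq:LZ}
(k-\cL)Z\geq2\inner T{W_x+W_y}+\frac18\Big(Z^2+\frac{|z|^2}s\Big)-C\delta\sec^2s.
\end{equation}
\end{lemma}
\begin{proof}
At a given pair, use a frame with $E_1=e$. Let $\iota$ be the geodesic symmetry at the midpoint. The isometry $(x',y')\mapsto(\iota y',\iota x')$ fixes $(x,y)$ and preserves $d$. Its differential $(a,a')\mapsto(-a',-a)$ sends each $\xi_i$ to $\pm\xi_i$. Hence it fixes $\sum_i\nabla^2_{\xi_i,\xi_i}\nabla d$, and this vector has the form $(-b,b)$. (A cancellation of the same kind is the key step in \cite{AL}.)

Along the geodesic of $\M\times\M$ with velocity $\xi_1$, the vector $e$ is parallel. For $i\geq2$ we have $\xi_i=(E_i,E_i)$. The first two covariant derivatives of $2se=\exp_x^{-1}y$ along the geodesic with velocity $(E,E)$ are smooth in $(x,y,E)$. They vanish when $x=y$, and they vanish identically for the Euclidean metric, so they are $O(\delta s)$. Therefore $|b|\leq C\delta$, and the formula for $\cL e$ follows from \eqref{eq:Hessd}.

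Apply the product rule to $F=\inner{(p_x,p_y)}{\nabla d}$. By \eqref{eq:LH} and \eqref{eq:Hessd},
\begin{align*}
\cL F={}&\inner{\Ric e+b}{p_y-p_x}-\inner{\nabla V_y-\nabla V_x}e-2\inner T{H_x+H_y}\\
&-2\inner{Sz}z+2T(p_x,p_x)+2T(p_y,p_y)\\
\leq{}&-2\inner T{W_x+W_y}-|z|^2/s+C\delta(|F|+|z|),
\end{align*}
where we used the convexity of $V$. By \eqref{eq:Ls}, $\cL(2\tan s)=-2\sec^2s\,(Z+\tr T)$. Subtracting and using Young's inequality gives \eqref{eq:LZ}.
\end{proof}

We also need the derivatives of $Q=T/\delta$. Primes denote derivatives in $s$ at fixed $e$.

\begin{lemma}\label{lem:Q}
We have $0\leq Q\leq Cs$, $0\leq Q'\leq CQ/s$ and $0\leq Q''\leq CQ$. Moreover $Q=\sigma\sigma^*$ and
\begin{align*}
\nabla_{\xi_i}Q&=-\inner{E_i}eQ'+\sigma_i\sigma^*+\sigma\sigma_i^*,\\
\cL Q&=Q''+(\cL s)Q'+\sigma_0\sigma^*+\sigma\sigma_0^*+2\sum_{i=1}^n\sigma_i\sigma_i^*,
\end{align*}
where $|\sigma|\leq C\sqrt s$, $|\sigma_i|\leq C$ for $i\geq1$, and $|\sigma_0|^2\leq C(1+|z|^2/s+T(p_x,p_x))$.
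\end{lemma}
\begin{proof}
The first three inequalities are checked on the eigenspaces of $R_e$. Let $\alpha(t)=(\tan\sqrt t/\sqrt t)^{1/2}$, which is analytic near $0$, and put $\sigma=\sqrt{s/\delta}\,\alpha(s^2R_e)\,\mathsf r_e$. Then $Q=\sigma\sigma^*$ by \eqref{eq:root}. The map $(s,e)\mapsto\sigma$ is built from parallel tensors, and $|\sigma|+|\partial_e\sigma|+|\partial_e^2\sigma|\leq C\sqrt s$. The chain rule gives the two formulas with
\[
\sigma_i=\partial_e\sigma(TE_i),\qquad\sigma_0=\partial_e\sigma(\cL e)+\sum_i\partial_e^2\sigma(TE_i,TE_i).
\]
There is no mixed term in $s$ and $e$, because $\sum_i\inner{E_i}eTE_i=Te=0$. The bound on $\sigma_0$ follows from Lemma \ref{lem:LZ}.
\end{proof}

\section{Integrated concavity principles}\label{sec:concavity}

\subsection{The one-point principle}
Write $\Ent$ for entropy relative to $\mu$, and $\cW_1,\cW_2$ for the Wasserstein distances. We first show that the conclusion of Theorem \ref{thm:concavity} implies a version of the HWI inequality of Otto and Villani \cite{OV}. That inequality will in turn improve the conclusion.

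\begin{lemma}\label{lem:HWI}
Suppose that $0<\theta\leq1/(4\pi^2)$ and $\int\tr e^{-H/\theta}\leq1$. If $0\leq\phi\in\cH$, then
\begin{align}
\Ent(\phi^2\mu)&\leq4\,\cW_2(\phi^2\mu,\mu)\|\nabla\phi\|_2+4\pi^2\theta&&\text{when }\|\phi\|_2=1,\label{eq:HWI}\\
\int\phi^2\log_+^2\phi&\leq C\|\phi\|_\cH^2&&\text{when }\|\phi\|_2\leq1.\label{eq:Sobolev}
\end{align}
\end{lemma}
\begin{proof}
For \eqref{eq:HWI} we may assume, by approximation, that $\phi$ is smooth and positive on $\bar\Omega$. Let $\nu_t$ be the $\cW_2$-geodesic from $\phi^2\mu$ to $\mu$. It is carried by $\Omega$. The function $I(t)=\Ent(\nu_t)$ is the sum of $2\int v\,d\nu_t$ and the entropy relative to volume. The latter is convex because $\Ric\geq0$ \cite{CMS}. Since $H$ is bounded below, $m=\sup I$ is finite.

Let $h$ be the negative part of the least eigenvalue of $H$. Then $\int e^{h/\theta}\leq2$, so the Gibbs inequality gives $\int h\,d\nu_t\leq\theta(I(t)+1)$. Transport geodesics have length at most $\pi$. Therefore
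\[
I(t)\leq(1-t)I(0)+\pi^2\theta\,t(1-t)(m+1).
\]
This yields $m+1\leq2(I(0)+1)$, and then $\limsup_{t\downarrow0}(I(t)-I(0))/t\leq-\frac12I(0)+2\pi^2\theta$. On the other hand $I(t)\geq\int\log\phi^2\,d\nu_t$, with equality at $t=0$. By Cauchy--Schwarz, the derivative of the right side at $t=0$ is at least $-2\,\cW_2(\phi^2\mu,\mu)\|\nabla\phi\|_2$. This proves \eqref{eq:HWI}.

By \eqref{eq:HWI} and Jensen's inequality, every nonzero $0\leq\psi\in\cH$ satisfies
\[
\|\psi\|_2\log\frac1{\mu(\psi>0)}\leq C\|\psi\|_\cH.
\]
Apply this to $\psi_j=\min\{(\phi-2^j)_+,2^j\}$ for $j\geq1$. Since $\mu(\psi_j>0)\leq4^{-j}$, we get $j^24^j\mu(\phi\geq2^{j+1})\leq C\|\psi_j\|_\cH^2$. Summing over $j$ proves \eqref{eq:Sobolev}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:concavity}]
Let $\Phi=e^{-H/2\theta}$ and $\phi=|\Phi|$, with $\theta>0$ to be chosen. By \eqref{eq:boundary}, $\Phi$ vanishes to infinite order at $\partial\Omega$. Pair the equation \eqref{eq:LH} for $H$ with $\Phi^2$ and integrate. In an eigenbasis of $H$, the inequality $(a^2-b^2)\log(a/b)\geq2(a-b)^2$ gives
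\[
\int\inner{\Phi^2}{LH}=-\int\inner{\nabla\Phi^2}{\nabla H}\geq4\theta\|\nabla\Phi\|_2^2.
\]
The term containing $\nabla^2V$ is nonpositive. The terms containing $H^2$ and $\Ric$ are together at most $3|H\Phi|^2+C\delta^2\phi^2$, and $|H\Phi|^2\leq C\theta^2(1+\phi^2\log_+^2\phi)$. By \eqref{eq:root}, $\inner{\Phi^2}{\mathring RW}$ is the sum of $W(Y,Y)$ over the fields $Y=\mathsf r_{\Phi E_i}(E_j\wedge E_l)$ with $j<l$. So \eqref{eq:W} gives $\int\inner{\Phi^2}{\mathring RW}\geq-C\delta\|\Phi\|_\cH^2$. Altogether,
\[
\|\nabla\Phi\|_2^2\leq C\theta\Big(1+\int\phi^2\log_+^2\phi\Big)+\frac{C\delta}\theta\|\Phi\|_\cH^2.
\]
Since $\inner{\Phi^2}{H_+}\leq n\theta$, applying \eqref{eq:Friedrichs} to the fields $\Phi E_i$ gives $\|\Phi\|_2^2\leq C\|\nabla\Phi\|_2^2+C\theta$. We now fix $\theta=C_n\delta$ with $C_n$ large, and conclude that
\[
\|\Phi\|_\cH^2\leq C\theta\Big(1+\int\phi^2\log_+^2\phi\Big).
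\]
If $\|\Phi\|_2\leq1$, then \eqref{eq:Sobolev} applies and the integral can be absorbed. Thus, for small $\delta$,
\begin{equation}\label{eq:bootstrap}
\int\tr e^{-H/\theta}\leq1\quad\Longrightarrow\quad\int\tr e^{-H/\theta}\leq C\theta\leq\tfrac12.
\end{equation}

We finish with a continuity argument, as in \cite{SWYY}. The implication \eqref{eq:bootstrap} holds on each domain $\{\chi<t\}$ with $\chi(o)<t\leq0$. The integral is continuous in $t$, because the ground states vary smoothly up to the boundary and \eqref{eq:boundary} is locally uniform in $t$. As $t\downarrow\chi(o)$, the domains dilated by $(t-\chi(o))^{-1/2}$ converge smoothly to a Euclidean ellipsoid, and the rescaled potentials tend to zero. On the ellipsoid $H$ has a positive lower bound \cite{AC}. Smooth convergence and \eqref{eq:boundary} then give $H\geq c_\Omega/(t-\chi(o))$ on $\{\chi<t\}$, so the integral tends to $0$. Hence it is at most $\frac12$ for all $t$.
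\end{proof}

Let $f$ be the quotient of a second eigenfunction by $u$, normalized by $\|f\|_\infty=1$. It is smooth on $\bar\Omega$ and satisfies $Lf=-\Gamma f$ and $\int f=0$.

\begin{corollary}\label{cor:W1}
If $\Gamma\leq4$, then $\cW_1(f_-\mu,f_+\mu)\geq c$.
\end{corollary}
\begin{proof}
For $q\geq2$ we have $\|\nabla|f|^{q/2}\|_2^2=\frac{q^2\Gamma}{4(q-1)}\|f\|_q^q\leq2q\|f\|_q^q$. Following Gross \cite{Gr}, we differentiate in $q$ and use \eqref{eq:HWI}:
\[
\frac d{dq}\log\|f\|_q=\frac1{q^2}\Ent\Big(\frac{|f|^q\mu}{\|f\|_q^q}\Big)\leq Cq^{-3/2}.
\]
Integrating over $[2,\infty)$ gives $\|f\|_2\geq c$. Hence $\nu=(1+\frac12f)\mu$ has entropy at least $c$, while $\|\nabla(1+\frac12f)^{1/2}\|_2\leq C$. Since $\theta$ is small, \eqref{eq:HWI} gives $\cW_2(\nu,\mu)\geq c$. Finally $\cW_2(\nu,\mu)^2\leq\pi\cW_1(\nu,\mu)=\frac\pi2\cW_1(f_-\mu,f_+\mu)$.
\end{proof}

\subsection{The two-point principle}
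Let $(X_t,Y_t)$ be the diffusion generated by $\cL$, which is the mirror coupling of \cite{Ke}. Let $\tau$ be the time at which the two points meet; afterwards they move together. Each component is an $L$-diffusion, so it is $\mu$-symmetric and never reaches $\partial\Omega$. By \eqref{eq:Ls} there is a standard Brownian motion $B$ such that, for $t<\tau$,
\begin{equation}\label{eq:SDE}
ds=\sqrt2\,dB-(Z+2\tan s+\tr T)\,dt.
\end{equation}
Define the weight $M_t=\exp(-\int_0^tk)$. Eliminating $\int_0^tZ$ by means of \eqref{eq:SDE}, and using $0\leq2\tan s+\tr T\leq2\sec^2s$, we find
\begin{equation}\label{eq:M}
\tfrac12\exp\Big(-\frac{B_t}{\sqrt8}-2\int_0^t\sec^2s\Big)\leq M_t\leq2\exp\Big(-\frac{B_t}{\sqrt8}-\frac{3t}2\Big).
\end{equation}

Call a measure $\eta$ on $\{x\neq y\}$ \emph{admissible} if both marginals of $\eta/\cos s$ are at most $7\mu$. Start the process from such a measure, and define $\Pi$ and $\cE$ by
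\[
\int\phi\,d\Pi=\mathbb E_\eta\int_0^\tau M_t\,\phi(X_t,Y_t)\,dt,\qquad\cE=\int\Big(Z^2+\frac{|z|^2}s+T(p_x,p_x)+T(p_y,p_y)\Big)d\Pi.
\]
The following estimate takes the place of the pointwise inequality $Z\geq0$.

\begin{proposition}\label{prop:two-point}
Every admissible $\eta$ satisfies $\int Z\,d\eta\geq\frac1{16}\cE-C\delta$.
\end{proposition}

We first record some properties of $\Pi$. The upper bound in \eqref{eq:M} has $L^{10}$ norm at most $Ce^{-t/2}$, and its supremum over $t$ is integrable. The laws of $X_t$ and $Y_t$ are at most $7\mu$. By H\"older's inequality, the first marginal of $\Pi$ is therefore $\rho\mu$ with $\|\rho\|_{10}\leq C$, and
\begin{equation}\label{eq:Holder}
\int|\beta(x)|\,(1+|p_x|+|p_y|)\,d\Pi\leq C_\Omega\|\beta\|_2.
\end{equation}
The same holds with $x$ and $y$ exchanged. In particular $|W|$ and $|p|^2$, at either point, are $\Pi$-integrable.

Let $\phi$ be smooth on $\{x\neq y\}$ and tend to $0$ at the diagonal of $\Omega\times\Omega$. It\^o's formula, localization and dominated convergence give
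\begin{equation}\label{eq:Dynkin}
\int(k-\cL)\phi\,d\Pi=\int\phi\,d\eta
\end{equation}
when $\phi$ is bounded and $(k-\cL)\phi\in L^1(\Pi)$. If $\phi\in L^1(\eta)$ is only bounded below, and only the negative part of $(k-\cL)\phi$ is known to be integrable, then Fatou's lemma gives \eqref{eq:Dynkin} with $\leq$. This applies to $Z$, which is bounded below by \eqref{eq:standing} and \eqref{eq:boundary}. By \eqref{eq:LZ},
\begin{equation}\label{eq:Zint}
\int Z\,d\eta\geq\int\Big[2\inner T{W_x+W_y}+\frac18\Big(Z^2+\frac{|z|^2}s\Big)-C\delta\sec^2s\Big]d\Pi.
\end{equation}
It follows that $\cE<\infty$.

\begin{lemma}\label{lem:scalar}
We have $\int\big(s^{-1}+\sec^2s\,(1+\log\sec s)\big)\,d\Pi\leq C(1+\cE)$.
\end{lemma}
\begin{proof}
Take $\phi=\log\sec s+s\log(\pi/s)$. Then $\phi''=\sec^2s-s^{-1}$, $|\phi'|\leq\sec s+Cs^{-1/4}$ and $\log\sec s\leq\phi\leq C\sec s$. By \eqref{eq:Ls},
\begin{align*}
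(k-\cL)\phi&\geq s^{-1}+2\sec^2s\,\log\sec s-C(Z^2+\sec^2s+s^{-1/2})\\
&\geq\tfrac12s^{-1}+\sec^2s\,(1+\log\sec s)-C(1+Z^2).
\end{align*}
Admissibility gives $\int\phi\,d\eta\leq C$. Now apply \eqref{eq:Dynkin}.
\end{proof}

For a tensor $\mathsf a(x,y)$ based at $x$, let $\overline{\mathsf a}(x)$ be the density with respect to $\mu$ of the first marginal of $\mathsf a\,\Pi$. Thus the bar denotes integration in $y$ against a measure of mass $\rho(x)$. Put $N=\overline Q$, so that $0\leq N\leq C\rho$.

\begin{lemma}\label{lem:entropy}
For $0<\eps\leq1$ we have $\|\sqrt{N+\eps}\,\|_\cH^2\leq C(1+\cE)$.
\end{lemma}
\begin{proof}
\emph{Step 1: the equation for $N$.} Let $\beta$ be a symmetric two-tensor, smooth on $\bar\Omega$. By Lemma \ref{lem:Q},
\[
|\nabla_{\xi_i}Q|\leq C,\qquad|(\cL-k)Q|\leq C_\Omega(1+|p_x|+|p_y|).
\]
So \eqref{eq:Dynkin} applies to $\inner Q{\beta(x)}$ and gives
\begin{equation}\label{eq:weak}
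\int\inner N{L\beta}+\int\Big(2\sum_i\inner{\nabla_{\xi_i}Q}{\nabla_i\beta}+\inner{(\cL-k)Q}\beta\Big)d\Pi+\int\inner Q\beta\,d\eta=0.
\end{equation}
By \eqref{eq:Holder}, $|\int\inner N{L\beta}|\leq C_\Omega\|\beta\|_\cH$. The eigensections of $L$ in $\cH$ are Dirichlet eigensections of $\nabla^*\nabla+V$ divided by $u$, so they are smooth on $\bar\Omega$. Taking for $\beta$ the spectral truncations of $N$ shows that $N\in\cH$. Hence \eqref{eq:weak} extends to all $\beta\in\cH$, with first term $-\int\inner{\nabla N}{\nabla\beta}$.

Choose $\beta=-\log(N+\eps)$. By Lemma \ref{lem:Q}, the identity becomes
\begin{equation}\label{eq:entropy}
\int\sum_i\mathcal P_i=-\int\inner{Q''+(\cL s)Q'-kQ+\sigma_0\sigma^*+\sigma\sigma_0^*}\beta\,d\Pi-\int\inner Q\beta\,d\eta,
\end{equation}
where
\[
\mathcal P_i=-\inner{\nabla_iN}{\nabla_i\beta}+2\inner{\overline{\nabla_{\xi_i}Q}}{\nabla_i\beta}+2\inner{\overline{\sigma_i\sigma_i^*}}\beta.
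\]

\emph{Step 2: the right side of \eqref{eq:entropy} is at most $C(1+\cE)$.} The last term is at most $C$, since $-\beta\leq\log(1+C\rho)$. Let $\hat\beta=\sqrt{\beta^2}$. By Lemma \ref{lem:Q} and \eqref{eq:Ls}, the remaining integrand has absolute value at most
\[
\gamma\inner Q{\hat\beta}+\inner Q{\hat\beta^2}+|\sigma_0|^2,\qquad\gamma=C\Big(\sec^2s+\frac{|Z|}s\Big)\geq1.
\]
Apply the inequality $\gamma t+t^2\leq3e^t+\gamma\log\gamma$ to the eigenvalues $t\geq0$ of $\hat\beta$. We have
\[
\int\inner Q{e^{\hat\beta}}\,d\Pi=\int\tr(Ne^{\hat\beta})\leq\int\big(n+\tr(N^2+N)\big)\leq C,
\]
and
\[
(\tr Q)\,\gamma\log\gamma\leq C\big(\sec^2s\,(1+\log\sec s)+Z^2+s^{-1}\big).
\]
The claim follows from Lemma \ref{lem:scalar} and the bound on $\sigma_0$.

\emph{Step 3: a pointwise lower bound for $\mathcal P_i$.} Fix a point and an index $i$. Work in an eigenbasis of $N+\eps$, with eigenvalues $n_a$, and put $t_{ab}=(\nabla_i\beta)_{ab}$. Let $\ell_{ab}=(n_a-n_b)/\log(n_a/n_b)$ be the logarithmic mean, equal to $n_a$ if $n_a=n_b$. Then
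\begin{equation}\label{eq:divided}
(\nabla_iN)_{ab}=-\ell_{ab}t_{ab},\qquad(\nabla_i\sqrt{N+\eps}\,)_{ab}=-\frac{\ell_{ab}t_{ab}}{\sqrt{n_a}+\sqrt{n_b}}.
\end{equation}
Write $(\overline{\sigma\sigma_i^*})_{ab}=\sqrt{n_a}\,y_{ab}$. Since $\overline{\sigma\sigma^*}=N$ is diagonal, the rows of $\sigma$ are orthogonal for the inner product defined by the bar, and row $a$ has squared norm at most $n_a$. Bessel's inequality gives $\sum_ay_{ab}^2\leq(\overline{\sigma_i\sigma_i^*})_{bb}\leq C\rho$. Put $n_*=\max(1,\max_an_a)\leq1+C\rho$. Writing $2\beta_{bb}=(2\log(n_*/n_b)+16)-(2\log n_*+16)$, we obtain
\[
2\inner{\overline{\sigma_i\sigma_i^*}}\beta\geq\sum_{a,b}\Big(2\log_+\frac{n_a}{n_b}+16\Big)y_{ab}^2-C(1+\rho^2).
\]
The terms $\sigma_i\sigma^*+\sigma\sigma_i^*$ of $\nabla_{\xi_i}Q$ contribute $4\sum\sqrt{n_a}\,y_{ab}t_{ab}$ to $\mathcal P_i$. Minimizing over each $y_{ab}$ gives
\begin{equation}\label{eq:Pi}
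\mathcal P_i\geq\sum_{a,b}\Big(\ell_{ab}-\frac{2n_a}{8+\log_+(n_a/n_b)}\Big)t_{ab}^2-2\sum_{a,b}\overline{|Q'_{ab}|}\,|t_{ab}|-C(1+\rho^2).
\end{equation}
For $n_a\geq n_b$, put $r=\log(n_a/n_b)$ and $w_{ab}=w_{ba}=n_a/(1+r)^2$. We use the elementary bounds
\[
\frac1{1+r}\leq\frac{1-e^{-r}}r\leq\frac2{1+r},\qquad(1+r)^2e^{-r}\leq2.
\]
The average of the coefficients of $t_{ab}^2$ and $t_{ba}^2$ in \eqref{eq:Pi} is
\[
n_a\Big(\frac{1-e^{-r}}r-\frac1{8+r}-\frac{e^{-r}}8\Big)\geq\Big(\frac78-\frac14\Big)w_{ab}\geq\frac12w_{ab}.
\]
Next, $|Q'_{ab}|\leq C\sqrt{Q_{aa}Q_{bb}}/s\leq C\sqrt{Q_{bb}/s}$ and $n_b\leq2w_{ab}$. By Cauchy--Schwarz, $\overline{|Q'_{ab}|}\leq C(w_{ab}\,\overline{s^{-1}})^{1/2}$. Finally, \eqref{eq:divided} gives $|\nabla_i\sqrt{N+\eps}\,|^2\leq4\sum w_{ab}t_{ab}^2$. Therefore
\[
\mathcal P_i\geq\tfrac1{16}|\nabla_i\sqrt{N+\eps}\,|^2-C\big(1+\rho^2+\overline{s^{-1}}\big).
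\]
Integrate, and use Step 2 and Lemma \ref{lem:scalar}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:two-point}]
Apply \eqref{eq:W} to the fields $\sqrt{N+\eps}\,E_i$, sum over $i$, and let $\eps\to0$. Since $\overline T=\delta N$, Lemma \ref{lem:entropy} gives
\[
2\int\inner T{W_x}\,d\Pi\geq\int T(p_x,p_x)\,d\Pi-C\delta(1+\cE).
\]
The same holds at $y$ by symmetry. Inserting both into \eqref{eq:Zint} gives $\int Z\,d\eta\geq\frac18\cE-C\delta(1+\cE)$. This proves the proposition, as $\cE<\infty$ and $\delta$ is small.
\end{proof}

\section{Gap estimates}\label{sec:gap}

\subsection{The uniform estimate}
\begin{proof}[Proof of Theorem \ref{thm:uniform}]
We may assume $\Gamma\leq4$. The function $\sin s$ is a metric on $\Omega$. Let $\eta_0$ be a coupling of $f_-\mu$ and $f_+\mu$ which minimizes $w=\int\sin s\,d\eta_0$. By Corollary \ref{cor:W1}, $c\leq w\leq1$. Start the mirror coupling from $\eta_0$, and let $\eta_t$ be the distribution of $(X_t,Y_t)$ on $\{t<\tau\}$. The distributions of $Y_t$ and $X_t$ are at most $\mu$, and their difference is $e^{-\Gamma t}f\mu$. Kantorovich--Rubinstein duality gives
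\begin{equation}\label{eq:KR}
\int\sin s\,d\eta_t\geq e^{-\Gamma t}w.
\end{equation}
The measure $\eta=\int_0^1e^{3t}\cos s\;\eta_t\,dt$ is admissible. By \eqref{eq:Ls}, $\cL\sin s\leq-3\sin s-Z\cos s$. It\^o's formula for $e^{3t}\sin s$ and \eqref{eq:KR} give $\int Z\,d\eta\leq(1-e^{3-\Gamma})w$. With Proposition \ref{prop:two-point},
\begin{equation}\label{eq:master}
\tfrac1{16}\cE-C\delta\leq\int Z\,d\eta\leq(\Gamma-3)w.
\end{equation}
Hence $\Gamma\geq3-C\delta$.
\end{proof}

\subsection{The sharp estimate}
\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Suppose the theorem fails. Then, for some $K$, there is a sequence of problems \eqref{eq:standing} on rescalings of $\M$ with $\delta\to0$ and $\Gamma\leq3+K\delta$. Limits below are taken along this sequence, and constants may now depend on $\M$ and $K$. By homogeneity we may assume that $o$ is fixed. We use normal coordinates at $o$, in which the metrics converge to the Euclidean one. After passing to a subsequence, $\bar\Omega$ converges in the Hausdorff distance to a compact set $\Omega_\infty\subset\R^n$ of diameter at most $\pi$.

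\emph{Step 1: the coupling is nearly one-dimensional.} Let $\eta_t$ and $\eta$ be as above. By \eqref{eq:master}, $\cE\leq C\delta$ and $\int Z\,d\eta\leq C\delta$. Proposition \ref{prop:two-point} also applies to the restriction of $\eta$ to $\{Z<0\}$. Hence $\int|Z|\,d\eta\leq C\delta$.

The function $\phi=\sin s\cos^2s$ satisfies
\[
\cL\phi=6\sin s-15\phi-(Z+\tr T)\phi',\qquad|\phi'|\leq2\cos s.
\]
It\^o's formula for $(1-t)\phi$ and \eqref{eq:KR} give
\[
16\int_0^1\!\!\int\phi\,d\eta_t\,dt\geq6w\int_0^1(1-t)e^{-4t}\,dt-C\delta\geq c.
\]
Thus $\int\sin s\cos s\,d\eta\geq c$. So there is a fixed $a>0$ with $\eta\{a\leq s\leq\frac\pi2-a\}\geq c$. Let $\mathbb P$ be the law of the coupling started from the normalized restriction of $\eta$ to this set. Under $\mathbb P$, the laws of $X_t$ and $Y_t$ are at most $C\mu$.

For $0<\eps<a$, let $\tau_\eps$ be the minimum of $1$ and the exit time of $s$ from $(\eps,\frac\pi2-\eps)$. The bound $\cE\leq C\delta$ and the lower bound in \eqref{eq:M} show that, for each fixed $\eps$,
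\begin{equation}\label{eq:tight}
\frac1\delta\int_0^{\tau_\eps}\big(Z^2+|z|^2+T(p_x,p_x)\big)\,dt\quad\text{is bounded in probability.}
\end{equation}
Put $\tau_*=\tau_{a/2}$. By \eqref{eq:SDE} and \eqref{eq:tight}, there is $t_0\in(0,1)$ such that eventually $\mathbb P(\tau_*>t_0)\geq\frac12$.

\emph{Step 2: the pair lies on a diameter.} By a \emph{diameter} we mean an oriented segment of length $\pi$ with endpoints in $\Omega_\infty$. By the parallelogram law, two diameters with the same direction coincide. Fix $t\in[0,t_0]$, and pass to a subsequence along which the distribution of $(X_t,Y_t)$ on $\{\tau_*>t\}$ converges. Let $(x_*,y_*)$ be in the support of the limit. We claim that $x_*$ and $y_*$ lie, in this order, on a diameter.

Put $s_*=\frac12|x_*-y_*|$ and $\ell=\frac\pi2-s_*$. Both are at least $a/2$. Fix $0<\eps<a/40$. The event
\[
G=\{\tau_*>t,\ |X_t-x_*|<\eps,\ |Y_t-y_*|<\eps\}
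\]
eventually has probability at least some $c_\eps>0$. For small $h>0$, let $G'$ be the event that
\[
|\sqrt2(B_{t+r}-B_t)-r(\ell-5\eps)/h|<\eps\quad\text{for }0\leq r\leq h.
\]
It is independent of $G$, and $\mathbb P(G')\geq\frac12e^{-\ell^2/4h}$ by the Cameron--Martin formula. Suppose $h$ is small in terms of $\eps$. By \eqref{eq:tight}, outside an event of probability $o(1)$, the drift in \eqref{eq:SDE} moves $s$ by less than $\eps$ during $[t,(t+h)\wedge\tau_\eps]$. On the rest of $G\cap G'$, therefore, $s_{t+r}$ stays within $4\eps$ of $s_*+r(\ell-5\eps)/h$. It follows that $\tau_\eps>t+h$ and $s_{t+h}\geq\frac\pi2-9\eps$ there. Hence
\begin{equation}\label{eq:lower}
\mathbb P\big(G,\ d(X_{t+h},Y_{t+h})\geq\pi-18\eps\big)\geq\tfrac12c_\eps e^{-\ell^2/4h}-o(1).
\end{equation}
On the other hand, the Davies--Gaffney inequality \cite{Da} states that
\[
\int_{U_1}e^{hL}1_{U_2}\,d\mu\leq\sqrt{\mu(U_1)\mu(U_2)}\;e^{-d(U_1,U_2)^2/4h}.
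\]
So eventually $\mathbb P(G,\ |X_{t+h}-x_*|\geq\ell+3\eps)\leq Ce^{-(\ell+\eps)^2/4h}$, and likewise for $Y$. Fix $h$ so small that the sum of these two bounds is less than $\frac14c_\eps e^{-\ell^2/4h}$. By \eqref{eq:lower}, $\Omega$ eventually contains two points at distance at least $\pi-18\eps$ which are within $\ell+3\eps$ of $x_*$ and $y_*$ respectively.

Pass to the limit and then let $\eps\to0$. We find $x',y'\in\Omega_\infty$ with $|x'-y'|=\pi$, $|x'-x_*|\leq\ell$ and $|y'-y_*|\leq\ell$. Since $2\ell+|x_*-y_*|=\pi$, equality holds in the triangle inequality. This proves the claim.

\emph{Step 3: Killing fields.} Since $\Ric>0$, the space $\M$ has no Euclidean factor. The isotropy algebra at each point is therefore the image of $\mathcal R$ \cite{He}. It follows that $\nabla U$ lies in that image at every point, for every Killing field $U$. The nonzero eigenvalues of $\mathcal R$ are at least $c\delta$. Hence
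\[
\inner{\nabla_{p_x}U}e^2\leq\frac C\delta|\nabla U|^2R_e(p_x,p_x)\leq\frac C{\delta s}|\nabla U|^2\,T(p_x,p_x).
\]
Suppose $|U|+|\nabla U|\leq C$ on $\Omega$. Then $|\nabla^2U|\leq C\delta$ by the Killing equation. Put $J_U=\inner{U(x)}e$. For $s\geq a/2$, \eqref{eq:Ls} and Lemma \ref{lem:LZ} give
\begin{equation}\label{eq:J}
\begin{gathered}
\nabla_{\xi_i}J_U=\inner{\nabla_{E_i}U}e+O(\delta),\\
|\cL J_U|^2\leq C\big(\delta^2+|z|^2+T(p_x,p_x)\big)+\frac C\delta|\nabla U|^2\,T(p_x,p_x).
\end{gathered}
\end{equation}

First take the fields with $U(o)=E_i$ and $\nabla U(o)=0$. They satisfy $|\nabla U|\leq C\delta$ and converge to the coordinate fields. By \eqref{eq:tight} and \eqref{eq:J}, both the martingale part and the drift of $J_U$ tend to $0$ in probability on $[0,\tau_*]$. So the direction $e$ is constant in time in the limit. Combining this with Step 2, we see that for each $t\leq t_0$, in the limit on $\{\tau_*>t_0\}$, the pairs $(X_0,Y_0)$ and $(X_t,Y_t)$ lie on the same diameter.

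Next let $\Lambda$ run over an orthonormal basis of the isotropy algebra at $o$, and take $U(x)=\Lambda x$. Let $J$ be the vector formed by the corresponding functions $J_U$. Its components converge uniformly to $\inner{\Lambda x}e$, which depends only on the oriented line through $x$ and $y$. Hence, for each $t\leq t_0$,
\begin{equation}\label{eq:frozen}
J_t-J_0\to0\quad\text{in probability on }\{\tau_*>t_0\}.
\end{equation}

Write $J_{t\wedge\tau_*}=J_0+m_t+\int_0^{t\wedge\tau_*}\cL J$, where $m$ is a martingale. By \eqref{eq:tight} and \eqref{eq:J}, $\int_0^{\tau_*}|\cL J|^2$ is bounded in probability. Until time $\tau_*$, the total quadratic variation $\langle m\rangle$ grows at rate $2\sum_\Lambda|\Lambda e|^2+o(1)$. This rate lies between two positive constants. Indeed, if $\Lambda e=0$ for all $\Lambda$, then $R_e=0$, which contradicts $\Ric>0$.

Divide $[0,t_0]$ into $q$ equal intervals. The sum of the squared increments of $m$ differs from $\langle m\rangle_{t_0}$ by at most $Cq^{-1/2}$ in $L^2(\mathbb P)$. The sum of the squared increments of the drift is at most $q^{-1}\int_0^{\tau_*}|\cL J|^2$. Fix $q$ large. Then, with probability at least $\frac14$, we have $\tau_*>t_0$ and the sum of the squared increments of $J$ is at least $ct_0$. This contradicts \eqref{eq:frozen}.
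\end{proof}

\section{Sharpness and examples}\label{sec:examples}

\subsection{Sharpness}
The constant $3\pi^2$ cannot be increased on any $\M$. To see this, approximate a thin Euclidean box by a smooth uniformly convex domain, and place small copies of that domain in normal coordinates. These copies are convex in $\M$, and $D^2(\lambda_2-\lambda_1)$ converges to the Euclidean value.

The assumption $\Ric>0$ is necessary in Theorem \ref{thm:sharp} when $K>0$. If $\M=\M'\times\R$, then the domain $B_\eps\times(0,l)$ has gap $3\pi^2/l^2$ for small $\eps$, and its diameter tends to $l$. Nonnegative sectional curvature is also necessary: Khan and Nguyen \cite{KN} showed that one negatively curved tangent plane produces convex domains with $D^2(\lambda_2-\lambda_1)$ arbitrarily small.

\subsection{Examples}
Theorem \ref{thm:sharp} applies to compact semisimple Lie groups with bi-invariant metrics, to the real, complex and quaternionic Grassmannians of dimension at least two, to the remaining irreducible symmetric spaces of compact type, and to products and quotients of these. This includes $\CP^m$, and also $\Sph^2\times\Sph^2$, for which Korevaar \cite{Kor87} asked whether ground states have convex level sets. On each of these spaces with non-constant curvature, the counterexamples of \cite{Hsu} can be taken to have diameter less than $D_0$. They are therefore convex domains which satisfy the sharp gap estimate although their ground states are not quasiconcave.

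\end{document}
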